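# Energy dissipation for the Euler equations at the critical Onsager regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge2$ we construct a bounded weak solution of the unforced incompressible Euler equations on $\mathbb T^d$ that belongs to $L^\infty_tB^{1/3}_{3,\infty}$ and has strictly decreasing kinetic energy. This settles the endpoint case of Onsager's conjecture in its $L^3$-based form. The solution is smooth outside four moving flat hypersurfaces, at which rows of smooth vortex pairs accumulate.

## 1. Introduction

Consider the Euler equations
$$\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=0,\qquad \operatorname{div}u=0.$$
The dissipation $D$ of a bounded weak solution is defined as in [DR] by
$$\partial_t\tfrac12|u|^2+\operatorname{div}\big((\tfrac12|u|^2+p)u\big)=-D.$$
Onsager conjectured that one third of a derivative is the threshold for energy conservation.

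### Previous results

*Conservation.* After work of Eyink and of Constantin, E and Titi [CET], energy conservation was proved in $L^3_tB^{1/3}_{3,c_0}$ by Cheskidov, Constantin, Friedlander and Shvydkoy [CCFS]. De Rosa and Inversi [DI] proved it in $L^\infty_{t,x}\cap L^1_tBV$. De Rosa, Inversi and Nesi [DIN], extending [S], showed that a dissipation measure cannot charge hypersurfaces if $u$ and $p$ are bounded and have strong one-sided traces.

*Non-conservation.* Building on the method of De Lellis and Székelyhidi, Isett [I1] constructed non-conservative solutions in $C^\beta$ for every $\beta<1/3$. See [BDSV] for decreasing energy and [GR] for $d=2$. Solutions in $C_tB^\beta_{3,\infty}$, $\beta<1/3$, with further properties were obtained in [NV, GKN]. The closest approach to the endpoint is due to Isett [I2], with modulus of continuity
$$|h|^{\frac13-B\sqrt{\log\log|h|^{-1}/\log|h|^{-1}}}.$$

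The critical case was left open; see [I2] and the introduction of [DIN]. To my knowledge, the existing examples with exactly one third of a derivative are not solutions [CCFS], use an external force [CP], or have time integrability below $L^3$ [CL].

### New results

**Theorem 1.** Let $d\ge2$ and $T>0$. There is a weak solution $(u,p)\in L^\infty([0,T]\times\mathbb T^d)$ of the Euler equations, with $u\in C([0,T];L^2)$, such that:

1. $\|u(t)\|_{L^2}^2=\|u(0)\|_{L^2}^2-ct$ for some $c>0$.
2. $u\in L^\infty_tB^{1/r}_{r,\infty}$ for every $1\le r<\infty$. In particular,
$$\sup_t\|u(t,\cdot+h)-u(t,\cdot)\|_{L^3}\le C|h|^{1/3}.$$
3. $u(t)$ is smooth outside a union $\Sigma_t$ of four parallel flat hypersurfaces moving at constant speed, and $|\nabla^mu|\le C_m\operatorname{dist}(\cdot,\Sigma_t)^{-m}$ for all $m$.

Thus $c_0$ cannot be replaced by $\infty$ in [CCFS], and $BV$ cannot be replaced by $B^1_{1,\infty}$ in [DI]. Theorem 1 follows from a steady construction.

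**Theorem 2.** There is $L>0$ such that for all small $\alpha>0$ there is a bounded steady weak solution $(U,P)$ on $\mathbb R\times(\mathbb R/2\pi\mathbb Z)$ with
$$U=(1+\alpha\cos y,\,0),\quad P=p_-:=-\tfrac{1+\alpha^2}2\qquad (x<-L),$$
$$U=(1,0),\quad P=p_+:=-\tfrac12\qquad (x>L).$$
It is smooth for $|x|\neq L$, and $|\nabla^mU|\le C_m\big||x|-L\big|^{-m}$ for $|x|<L$. Its dissipation is $D_0(y)\,\mathcal H^1|_{\{x=-L\}}$, where
$$D_0(y)=\big(\alpha\cos y-\tfrac12\alpha^2\sin^2y\big)(1+\alpha\cos y)$$
has mean $\alpha^2/4$.

**Corollary 3 (an incompressible shock).** There is a bounded steady weak solution on $\mathbb R^2$, smooth off the line $\{x=0\}$ and locally in $B^{1/r}_{r,\infty}$ for all $1\le r<\infty$, with $D=c\,\mathcal H^1|_{\{x=0\}}$ and $c>0$.

So the trace hypothesis in [DIN] cannot be dropped, even at critical regularity and under the local energy inequality $D\geq0$. The solution in Theorem 1 does not satisfy that local inequality, since $D_0$ changes sign. The Hölder endpoint $C^{1/3}$ is not addressed.

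### The method

The construction has some resemblance to the work of Della Porta and Rüland [DPR] on the two-well problem. They use a building block of one fixed shape at every scale, arranging that its errors fit the tolerance of the next generation. Derivatives then grow geometrically rather than super-exponentially. They also use coordinates in which one defect can be corrected without disturbing the other.

Here the building block is a row of vortex pairs in a potential flow. Each row is four times finer than the preceding one and four times closer to the line $x=\pm L$. Three defects must be removed:

- the forces on the pairs, at high frequencies;
- the waves that the rows emit towards $x=\pm L$;
- the mismatch of momentum flux between rows, at low frequencies.

We remove the first by moving the pairs, and the other two by modulating their sizes in two disjoint frequency bands. A single fixed point argument replaces the convex integration iteration. Mass and momentum fluxes then match across $x=\pm L$, but the energy flux does not.

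Desingularization of vortex pairs is classical (see [SV]), and dipoles were used as building blocks for weak solutions in [BCK]. We prove the version we need.

## 2. A vortex pair in a nearly uniform stream

Write $z=x+iy$, and describe a planar velocity by $w=u_1-iu_2$. A stream function $\psi$ gives $w=-2i\partial_z\psi$ and vorticity $\omega=\Delta\psi$. The velocity induced by $\omega$ is $\frac1{2\pi i}\int\frac{\omega(z')}{z-z'}\,dA(z')$.

A holomorphic $w=G'$ has stream function $-\operatorname{Im}G$. It is a steady solution with $p=-|w|^2/2$, and then
$$(u_1^2+p)-iu_1u_2=\tfrac12w^2.\tag{1}$$

Let $\mathcal A_r$ be the space of bounded holomorphic functions on the disc of radius $r$. We write $\operatorname{Res}f=\frac1{2\pi i}\oint_{|\xi|=2}f\,d\xi$.

**Lemma 4.** For each $H$ in a neighbourhood of $0$ in $\mathcal A_3$ there is a smooth vorticity, supported in $\{|\eta|\le3/4\}$, whose induced velocity $w_H$ has these properties.

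(a) For $|\eta|>1$ we have $w_H(\eta)=-\eta^{-2}\gamma_H(1/\eta)$. The map $H\mapsto\gamma_H\in\mathcal A_1$ is real-analytic, and $\gamma_*:=\gamma_0(0)\ne0$.

(b) For every $m$, $w_H$ is bounded in $C^m$ uniformly in $H$.

(c) If $\operatorname{Res}(1+H+w_H)^2=0$, then $w=1+H+w_H$ is a smooth steady solution in $\{|\eta|<3\}$, with $p=-|w|^2/2$ for $|\eta|\ge1$.

*Proof.* **One core.** Fix a smooth radial $\omega_0\ge0$ of integral $2\pi$, equal to a positive constant for $r\le3/5$ and to zero for $r\ge9/10$. Its Newtonian potential $\psi_0$ satisfies $\psi_0'>0$ for $r>0$.

Let $\mathbb A=\{1/2\le r\le1\}$. Let $\Pi$ subtract from a function its mean on each circle, and put $Y=\Pi C^1(\mathbb A;\mathbb R)$. Extend each $\rho\in Y$, by a fixed bounded linear operator, to a $C^1$ function supported in $\{1/4\le r\le2\}$. For small $\rho$ set
$$\Phi_\rho(X)=X+\rho(X)X/|X|,\qquad \omega_\rho=c_\rho\,\omega_0\circ\Phi_\rho^{-1}.$$
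Here $c_\rho=1+O(\|\rho\|^2)$ normalizes the integral to $2\pi$. Let $\psi_\rho$ be the Newtonian potential of $\omega_\rho$. With $\phi=\Phi_\rho-\mathrm{id}$,
$$\psi_\rho(\Phi_\rho(X))=\frac{c_\rho}{2\pi}\int\Big[\log|X-X'|+\operatorname{Re}\log\Big(1+\frac{\phi(X)-\phi(X')}{X-X'}\Big)\Big](\omega_0\det D\Phi_\rho)(X')\,dA(X').$$
The difference quotient is $O(\|\rho\|)$, and its $X$-gradient is $O(\|\rho\|/|X-X'|)$, which is integrable. The logarithmic series therefore converges in $C^1$. So $\rho\mapsto\Pi(\psi_\rho\circ\Phi_\rho)$ is analytic near $0$ in $Y$, with derivative
$$T\rho=\psi_0'\rho-\Delta^{-1}(\omega_0'\rho).$$
This is an isomorphism plus a compact operator, so it has index zero.

Suppose $T\rho=0$. Then $\varphi=\Delta^{-1}(\omega_0'\rho)$ decays at infinity and solves $\Delta\varphi=(\omega_0'/\psi_0')\varphi$. Write its $m$-th angular mode, $|m|\ge1$, as $\psi_0'\chi$. Since $\psi_0'$ solves the equation for the mode $m=1$,
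$$(r\psi_0'^2\chi')'=(m^2-1)\psi_0'^2\chi/r.$$
Multiply by $\bar\chi$ and integrate. There are no boundary terms, since $\chi$ is a multiple of $r^{|m|-1}$ near $0$ and of $r^{1-|m|}$ near infinity. Hence $\chi$ is constant for $|m|=1$ and zero otherwise, and $\ker T=\operatorname{span}(\cos\theta,\sin\theta)$.

By symmetry of $\Delta^{-1}$, we have $\int(T\rho)\nabla\omega_0=0$ for all $\rho$. No nonzero linear function has this property. So if $Y_0$ is a closed complement of $\ker T$, then
$$Y_0\times\mathbb C\ni(\rho,\lambda)\mapsto T\rho+\operatorname{Im}(\lambda X)\in Y\quad\text{is an isomorphism.}\tag{2}$$

**Two cores.** Take $\omega=\omega^++\omega^-$, where $\omega^\pm(\eta)=\mp\ell^{-2}\omega_{\rho_\pm}((\eta\mp b)/\ell)$. The two cores induce
$$w^\pm(\eta)=\mp\frac1{2\pi i}\int\frac{\omega_{\rho_\pm}(X)}{\eta\mp b-\ell X}\,dA(X).$$
Put $v_\pm=1+H+w^\mp$. Let $G_\pm$ be the primitive of $v_\pm$ near $\pm b$ that vanishes at $\pm b$, and let
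$$M_\pm=\frac1{2\pi}\int v_\pm(\pm b+\ell X)\,\omega_{\rho_\pm}(X)\,dA(X),$$
$$\Psi_\pm(X)=\mp\psi_{\rho_\pm}(X)-\operatorname{Im}G_\pm(\pm b+\ell X)+\operatorname{Im}(\lambda_\pm X).$$
Consider the system
$$\Pi(\Psi_\pm\circ\Phi_{\rho_\pm})=0,\qquad M_++M_-=0\tag{3}$$
for $\rho_\pm\in Y_0$ and $\lambda_\pm,b\in\mathbb C$. Changing variables by $\Phi_{\rho_\pm}$ in the integrals shows that it is analytic in the unknowns and in $(\ell,H)$, including at $\ell=0$.

At $(\ell,H)=(0,0)$, the first two equations do not involve $b$, and the last reads $2-i/b=0$. Thus $\rho_\pm=0$, $\lambda_\pm=0$, $b=i/2$ is a solution, and it is nondegenerate by (2). The implicit function theorem gives a solution analytic in $(\ell,H)$.

At $(0,0)$ we have $w^++w^-=-1/(\eta^2+\frac14)$. Fixing a small $\ell>0$ and setting $w_H=w^++w^-$ gives (a).

On $\Phi_{\rho_\pm}(\mathbb A)$ the function $\Psi_\pm$ is $C^{1,1/2}$ and has nonvanishing radial derivative. By (3), its level curves are the polar graphs $r+\rho_\pm(r,\cdot)$, of mean radius $r$. Hence $\omega_{\rho_\pm}=c_{\rho_\pm}\omega_0(\bar r(\Psi_\pm))$ there, where $\bar r(t)$ is the mean radius of $\{\Psi_\pm=t\}$. The function $\bar r$ is as regular as $\Psi_\pm$, and $\omega_0$ is locally constant near $\partial\mathbb A$. Iterating Schauder estimates gives smoothness and (b).

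By (3), $\omega_{\rho_\pm}\nabla^\perp\Psi_\pm$ is divergence free with compact support, so its integral vanishes. The self-induced velocity contributes nothing to this integral, because its kernel is odd. Therefore $\lambda_\pm=\ell M_\pm$. Oddness of the kernel also gives
$$\operatorname{Res}(1+H+w_H)^2=\frac1{\pi i}\int\omega\,(1+H)\,dA=2i(M_+-M_-).$$
If this vanishes, then $M_\pm=0$ and $\lambda_\pm=0$. So $\Psi_\pm$ is the true stream function $\psi$ near each core, up to a constant. Then $\omega\nabla\psi$ is curl free, and equals $\nabla B$ for a smooth $B$ vanishing on $\{|\eta|\ge1\}$. Taking $p=B-|w|^2/2$ proves (c). ∎

## 3. Rows of pairs

### Parameters

We choose a large number $R$, and then $L$ large depending on $R$. Until Section 6, $C$ is an absolute constant, $C_R$ depends only on $R$, and $o(1)$ refers to $L\to\infty$ with $R$ fixed. All estimates are uniform in the row index. Put
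$$q=e^{-3L/4},\qquad\varepsilon=q^{11/10},\qquad\delta=q^3,\qquad\kappa=\gamma_*\delta^2.$$
For $k\in\mathbb Z$ put
$$N_k=4^{|k|},\qquad x_k=\operatorname{sgn}(k)\,L(1-N_k^{-1}),\qquad t_k=RN_k/L.$$
Row $k$ has $N_k$ sites on the cylinder $\mathbb C/2\pi i\mathbb Z$. The local coordinate at site $j$ is
$$\xi=N_k(z-x_k)-2\pi ij.$$
When working on row $k$ we write $\tau=n/N_k$, and often omit the index $k$.

Away from the sites the velocity will be $w=1-\kappa W$, where $W=W_e+\sum_kW_k$. The field $W_k$ is induced by row $k$, and
$$W_e(z)=\frac\alpha\kappa\,\frac{\sinh(z-L)}{\sinh2L}=\sum_{n=\pm1}a^e_k(n)\,e^{n(z-x_k)}.$$
Set $a_k^e(n)=0$ for other $n$. With $U_-=1+\alpha\cos y$ and $U_+=1$, we have
$$\operatorname{Re}\big(1-\kappa W_e(\pm L+iy)\big)=U_\pm.\tag{4}$$
Define $\sigma_\pm(y)=\sum\hat\sigma_\pm(n)e^{iny}$ by
$$1-2\kappa W_e(\pm L+iy)+\kappa^2\sigma_\pm(y)=2(p_\pm+U_\pm^2).\tag{5}$$
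These are trigonometric polynomials of mean zero. We choose $\alpha$ last, so small that
$$|a_k^e(\pm1)|\le q^4\quad\text{for all }k,\qquad\sum_n|\hat\sigma_\pm(n)|\le q^4.\tag{6}$$

### Wiener norms

For an $N$-periodic sequence $f=(f_j)$ in a complex Banach space, set
$$\hat f(n)=\frac1N\sum_{j\bmod N}f_je^{-2\pi ijn/N},\qquad\|f\|=\sum_{n\bmod N}|\hat f(n)|.$$
Residues are represented in $(-N/2,N/2]$. This norm dominates $\sup_j|f_j|$.

A bounded real $l$-linear map, applied at each $j$, is bounded for these norms with an extra factor at most $2^l$. To see this, expand each argument in sines and cosines. Consequently, real-analytic maps act on small balls in these norms, with bounds independent of $N$.

### Configurations

Let $\mathcal G$ be the space of bounded holomorphic functions on $\{|\xi|>1\}$ that are $O(\xi^{-2})$ at infinity. Row $k$ is described by $N_k$-periodic sequences $\mu_j\in\mathbb R$, $\zeta_j\in\mathbb C$ and $\varphi_j\in\mathcal G$, through
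$$g_j(\xi)=\frac{1+\mu_j}{(\xi-\zeta_j)^2}+\varphi_j(\xi),\qquad W_k(z)=\sum_{j\in\mathbb Z}g_j\big(N_k(z-x_k)-2\pi ij\big).$$
For $k\ge1$ define two bands of integers,
$$E_k=\{-4t_k\le n<-t_k\},\qquad J_k=\{|n-N_k/4|\le t_k\}.$$
Put $E_{-k}=-E_k$, $J_{-k}=-J_k$ and $E_0=J_0=\emptyset$. For large $L$:

- the four sets $\pm E_k,\pm J_k$ are disjoint and lie in $\{t_k<|n|<N_k/2\}$;
- $|\tau|\ge1/5$ on $J_k$;
- the sets $E_k$, $k\geq1$, partition the negative integers.

Let $\mathcal K$ be the set of configurations in which every row satisfies the following conditions. The transform $\hat\mu$ is supported in $\pm(E_k\cup J_k)$, and $\hat\zeta(n)=0$ for $|n|\le t_k$. Moreover, with $v(n)=|\hat\mu(n)|+|\tau\hat\zeta(n)|$ and sums over residues,
$$\sum_{n\in\pm J_k}v(n)\le Rq,\qquad\sum_{n\notin\pm J_k}v(n)\le\varepsilon,\qquad\|\varphi\|\le q^2.\tag{7}$$
On $\mathcal K$ we have $\|\mu\|+\|\zeta\|\le C_Rq$, and hence
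$$g_j=\xi^{-2}+\mu_j\xi^{-2}+2\zeta_j\xi^{-3}+\tilde g_j,\qquad\|\tilde g\|\le C_Rq^2.\tag{8}$$

The reflection $z\mapsto-z$ exchanges rows $k$ and $-k$, sends $g_j(\xi)$ to $g_{-j}(-\xi)$, and preserves $\mathcal K$. It replaces $W_e(z)$ by $W_e(-z)$ and $\sigma_\pm(y)$ by $\sigma_\mp(-y)$, preserving (6). **We give definitions and estimates for $k\ge0$. Those for $k<0$ are obtained by reflection.**

### Emitted and incoming waves

The field $W_k$ decays as $x\to\pm\infty$. It therefore equals $\sum_{n>0}e_k(n)e^{n(z-x_k)}$ to the left of the row, and $\sum_{n<0}e_k(n)e^{n(z-x_k)}$ to the right. Cauchy's theorem gives
$$e_k(n)=-\operatorname{sgn}(n)\operatorname{Res}\big(\hat g(n)e^{-\tau\xi}\big).$$
Elements of $\mathcal G$ have zero residue, so (8) yields
$$e_k(n)=|\tau|\,\mathbf 1_{N_k\mid n}+|\tau|\big(\hat\mu(n)-\tau\hat\zeta(n)\big)+\tilde e_k(n),\qquad|\tilde e_k(n)|\le C|\tau|e^{2|\tau|}\,|\hat{\tilde g}(n)|.\tag{9}$$
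We call these terms the harmonic, linear and nonlinear parts. For $0<|n|\le t_k$ only the nonlinear part is present.

Define the incoming coefficients at row $k\geq0$ by $a_k(0)=0$ and, for $n\ne0$,
$$a_k(n)=a_k^e(n)+\begin{cases}-\sum_{m\ge k}e_m(n)e^{n(x_k-x_m)},&-t_k\le n<0,\\[2pt] \sum_{m:\,(m-k)n>0}e_m(n)e^{n(x_k-x_m)},&\text{otherwise.}\end{cases}\tag{10}$$
The second formula is the true coefficient of $W-W_k$ near row $k$. The first will agree with it once equation (E) below holds.

The field seen by site $j$ is the following element of $\mathcal A_3$:
$$h_j(\xi)=\sum_{l\ne0}g_{j-l}(\xi+2\pi il)+A_j(\xi),\qquad A_j(\xi)=\sum_na_k(n)e^{2\pi ij\tau}e^{\tau\xi}.$$
Convergence follows from Lemma 5 below. On $|\xi|=2$ put $Q_j=(g_j+h_j)^2$, and define
$$F_j=\operatorname{Res}Q_j,\qquad V_k(n)=\operatorname{Res}\big(\hat Q(n)(e^{-\tau\xi}-1)\big).$$
The number $F_j$ measures the force on pair $j$.

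For $k\ge1$, let $\Gamma_k$ be the line $x=x_k-3/N_k$. Let $S_k(n)$ be the coefficient of $e^{n(z-x_k)}$, on $\Gamma_k$, in
$$\Big(\sum_{n'}a_k(n')e^{n'(z-x_k)}+\sum_{n'>0}e_k(n')e^{n'(z-x_k)}\Big)^2.$$

### The equations

For $k\ge1$, and by reflection for $k\le-1$, we require
$$\hat F(n)=0\qquad(t_k<|n|\le N_k/2),\tag{F}$$
$$\mathcal E_k(n):=\sum_{m\in\mathbb Z}e_m(n)e^{n(x_k-x_m)}=0\qquad(n\in E_k),\tag{E}$$
$$\mathcal S_k(n):=S_k(n)+\sum_{m\ge k}V_m(n)e^{n(x_k-x_m)}-\hat\sigma_+(n)e^{n(x_k-L)}=0\qquad(|n|\le t_k).\tag{S}$$
At every site of every row, $g_j$ must also come from an actual vortex pair. With
$$s_j=\delta\sqrt{1+\mu_j},\qquad H_j(\eta)=-\kappa h_j(\zeta_j+s_j\eta),$$
we require
$$\varphi_j(\xi)=\frac{1+\mu_j}{(\xi-\zeta_j)^2}\Big[\gamma_*^{-1}\,\gamma_{H_j}\Big(\frac{s_j}{\xi-\zeta_j}\Big)-1\Big].\tag{P}$$
By Lemma 4(a), this says that $-\kappa g_j(\xi)=w_{H_j}((\xi-\zeta_j)/s_j)$ for $|\xi|>1$.

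## 4. Estimates on $\mathcal K$

For $k\ge1$, the first harmonic of row $k-1$ contributes exactly $q$ to $a_k(-N_k/4)$. We show that all other incoming waves are much smaller. Put
$$\tilde a_k=a_k-q\,\mathbf 1_{\{n=-N_k/4\}},\qquad \tilde a_0=a_0,\qquad \varpi(n)=e^{4|\tau|}/|\tau|.$$

**Lemma 5.** For $k\ge0$,
$$\sum_{|n|>t_k}\varpi|\tilde a_k|\le\big(Ce^{-R/2}+o(1)\big)\varepsilon,\tag{11}$$
$$\sum_{|\tau|\ge1/2}\varpi|a_k|\le C_Rq^{5/4},\tag{12}$$
$$\sum_{|n|\le t_k}|a_k|+\sum_{|\tau|\ge1-R/L}\varpi|a_k|\le C_Rq^2.\tag{13}$$
For $k\ge1$,
$$\sum_{\tau\le-3/4}\varpi|a_k|\le Cq^3.\tag{14}$$

*Proof.* For $m\ne k$ put $\tau'=n/N_m$ and $\nu=\max(|\tau|,|\tau'|)$. The positions of the rows give $e^{-|n||x_k-x_m|}\le q^{\theta\nu}$, where we may take
$$\theta=1\ \text{ always},\qquad\theta=\tfrac54\ \text{ if }|k-m|\ge2,\qquad\theta=8\ \text{ if }km<0.$$

Suppose $|c_m(n)|\le|\tau'|e^{2|\tau'|}\rho_m(n)$, where $\rho_m\geq0$ is $N_m$-periodic with sum at most $M$ over a period. We claim that for $\nu_0\ge\tau_0\ge R/L$ and $\theta\geq1$,
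$$\sum_m\ \sum_{|\tau|\ge\tau_0,\ \nu\ge\nu_0}\varpi(n)\,|c_m(n)|\,q^{\theta\nu}\le CM\,\frac{\nu_0}{\tau_0}\,(e^6q^\theta)^{\nu_0}.\tag{15}$$
Put $q_1=e^6q^\theta$, so that $q_1^{\nu_0}\le e^{-R/2}\le\frac12$. Write $N_k/N_m=4^j$; each $j\in\mathbb Z$ occurs at most twice. Each summand is at most $4^jq_1^\nu\rho_m(n)$, and $\nu\ge\max(\nu_0,4^j\tau_0)$.

Within a residue class modulo $N_m$, the numbers $n/\min(N_k,N_m)$ are at least $1$ apart. So the sum over $n$ is at most $CM4^jq_1^{\max(\nu_0,4^j\tau_0)}$. Summing separately over $4^j\le\nu_0/\tau_0$ and $4^j>\nu_0/\tau_0$ proves (15).

The contribution of $a_k^e$ is negligible in all four estimates, by (6).

For (11), apply (15) with $\tau_0=R/L$ to the parts of $e_m$ as follows. We take $\theta=1$, except in the fourth line, where $\theta=5/4$.

| Part of $e_m$ | $M$ | $\nu_0$ | Bound |
|---|---|---|---|
| linear, with $\lvert\tau'\rvert\le\frac12$ and $n\notin\pm J_m$ | $\varepsilon$ | $R/L$ | $Ce^{-R/2}\varepsilon$ |
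| rest of the linear part | $C_Rq$ | $1/5$ | $C_RLq^{6/5}$ |
| nonlinear | $C_Rq^2$ | $R/L$ | $C_Rq^2$ |
| harmonic, $\lvert m-k\rvert\ge2$ | $1$ | $1$ | $CLq^{5/4}$ |
| harmonic, $\lvert m-k\rvert=1$, without the subtracted term | $1$ | $2$ | $CLq^2$ |

The last four bounds are $o(\varepsilon)$.

For (12), take $\tau_0=1/2$. The non-harmonic parts have $M=C_Rq$ and contribute at most $C_Rq^{3/2}$. The harmonic parts contribute at most $Cq^{5/4}$, as in the table.

For the second sum in (13), take $\tau_0=1-R/L$. The non-harmonic parts contribute at most $C_Rq^{2-R/L}\le C_Rq^2$. For the harmonic parts, $\nu\ge3$ if $N_m<N_k$, $\nu\ge4$ if $N_m>N_k$, and $\theta=8$ if $m=-k$. They contribute at most $Cq^3$.

The first sum in (13) involves only the nonlinear parts $\tilde e_m(n)$ with $m\ge k$, multiplied by factors at most $e^R$. By (8) and (9), these contribute at most $C_Rq^2\sum_{m\ge k}t_k/N_m$.

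In (14) only rows $m<k$ contribute. If $0\le m<k$, then $\nu\ge3$. If $m<0$, then $\theta=8$. Apply (15) with $\tau_0=3/4$ and $M=C$. ∎

In particular,
$$\sum_ne^{3|\tau|}|\tilde a_k(n)|\le C\varepsilon,\qquad\|h-h^0\|\le C_Rq,\qquad h^0(\xi):=\sum_{l\ne0}(\xi+2\pi il)^{-2}.\tag{16}$$

**Lemma 6.** For $|\tau|\le1/2$,
$$\hat F(n)=\tfrac12\tau(1-|\tau|)^2\big(\tau\hat\zeta(n)-\beta\hat\mu(n)\big)+2\sum_{n'\equiv n\ (N_k)}\frac{n'}{N_k}a_k(n')+\hat{\tilde F}(n),$$
where $\|\tilde F\|\le C_Rq^2$ and
$$\beta=\beta(\tau)=\frac{2(1-2|\tau|)}{3(1-|\tau|)}\in[0,\tfrac23].$$

*Proof.* We have $F_j=2\operatorname{Res}(g_jh_j)$, and $h^0$ is even. By (8) and (16),
$$F_j=\sum_{l\ne0}\Big[-\frac{4\mu_{j-l}}{(2\pi il)^3}+\frac{12(\zeta_j-\zeta_{j-l})}{(2\pi il)^4}\Big]+2A_j'(0)+\tilde F_j,$$
with $\|\tilde F\|\le C_Rq^2$. Now use the Fourier series of the Bernoulli polynomials:
$$\sum_{l\ne0}\frac{e^{-2\pi il\tau}}{(2\pi il)^3}=\frac{\tau(1-|\tau|)(1-2|\tau|)}{12},\qquad\sum_{l\ne0}\frac{1-e^{-2\pi il\tau}}{(2\pi il)^4}=\frac{\tau^2(1-|\tau|)^2}{24}.\qquad∎$$

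The next lemma says that the band $J_k$ controls the low frequencies of the momentum flux, through its interaction with the first harmonic of row $k-1$.

**Lemma 7.** For $k\ge1$,
$$\sum_{|n|\le t_k}\big|\mathcal S_k(n)-2q\,e_k(N_k/4+n)\big|=o(q^2).$$

*Proof.* By definition,
$$S_k(n)=\sum_{n'}a_k(n')a_k(n-n')+2\sum_{n'>0}e_k(n')a_k(n-n')+\sum_{0<n'<n}e_k(n')e_k(n-n').$$
We estimate each term in $\ell^1(\{|n|\le t_k\})$.

In the first sum, the square of the main wave has frequency $-N_k/2$, which is outside this range. The rest is at most $Cq\varepsilon$ by (16). The third sum contains only nonlinear parts and is at most $C_Rq^4$.

In the second sum, the main wave gives $2q\,e_k(N_k/4+n)$. It remains to bound the terms containing $\tilde a_k(n'')$, where $n''=n-n'$. For fixed $n''$, the indices $n'$ are distinct modulo $N_k$ and satisfy $|n'|\le|n''|+N_k$. By (9) and (16), the non-harmonic parts of $e_k$ therefore contribute at most
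$$C_Rq\sum_{n''}e^{3|n''|/N_k}|\tilde a_k(n'')|\le C_Rq\varepsilon.$$
The harmonic part requires $n''\le t_k-N_k$, so it contributes at most $Cq^3$ by (14).

Next we bound the terms $V_m$. Note that $V_m(0)=0$. On row $m$ write $g+h=\xi^{-2}+h^0+Z$, where $\|Z\|\le C_Rq$ as a sequence of continuous functions on $|\xi|=2$.

For $0<|n|\le t_m$ we have $\hat\mu(n)=\hat\zeta(n)=0$. Hence (8) and (13) give $\sum_{0<|n|\le t_m}|\hat Z(n)|\le C_Rq^2$. Since $\|Z^2\|\le C_Rq^2$, the same bound holds for $\hat Q$. Therefore
$$\sum_{0<|n|\le t_m}\frac{N_m}{|n|}\,|V_m(n)|\le C_Rq^2.\tag{17}$$
The terms $V_m$ in $\mathcal S_k$ thus contribute at most
$$e^R\,C_Rq^2\sum_{m\ge k}t_k/N_m\le C_Rq^2/L.$$
The term containing $\sigma_+$ is at most $e^Rq^4$. ∎

## 5. Solving the equations

**Proposition 8.** Some configuration in $\mathcal K$ satisfies (F), (E), (S) and (P).

*Proof.* We define a map $(\mu,\zeta,\varphi)\mapsto(\mu^*,\zeta^*,\varphi^*)$ on $\mathcal K$. On row $0$ put $\mu^*=\zeta^*=0$. On row $k\ge1$ put
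$$f(n)=\tau\hat\zeta(n)-\beta\hat\mu(n)-\frac{2\hat F(n)}{\tau(1-|\tau|)^2}\qquad\text{for residues with }|n|>t_k,$$
and
$$b(n)=\hat\mu(n)-\tau\hat\zeta(n)-\begin{cases}\mathcal E_k(n)/|\tau|,&n\in E_k,\\ \mathcal S_k(n-N_k/4)/(2q|\tau|),&n\in J_k.\end{cases}$$
Let $(\mu^*,\zeta^*)$ satisfy the reality and support conditions of $\mathcal K$, together with
$$\tau\hat\zeta^*-\beta\hat\mu^*=f\quad(|n|>t_k),\qquad\hat\mu^*-\tau\hat\zeta^*=b\quad(n\in E_k\cup J_k).\tag{18}$$
This system has a unique solution. On $E_k\cup J_k$ we have $\hat\mu^*=(f+b)/(1-\beta)$. Reality determines $\hat\mu^*$ on the disjoint set $-(E_k\cup J_k)$, and the first equation then determines $\hat\zeta^*$. Extending $f$ and $b$ by zero, and using $1-\beta\ge1/3$, we get
$$v^*(n)\le C\sum_\pm\big(|f(\pm n)|+|b(\pm n)|\big).\tag{19}$$
Negative rows are treated by reflection. On every row, let $\varphi_j^*$ be the right side of (P). A fixed point of this map solves all four equations.

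**The map preserves $\mathcal K$.** By Lemma 6 and $|\tau|\geq R/L$,
$$|f(n)|\le C|a_k(n)|+CL\Big(|\hat{\tilde F}(n)|+\sum_{n'\equiv n,\ n'\ne n}\frac{|n'|}{N_k}|a_k(n')|\Big).$$
So (11) and (12) give
$$|f(-N_k/4)|\le Cq,\qquad\sum_{n\ne-N_k/4}|f(n)|\le\big(Ce^{-R/2}+o(1)\big)\varepsilon.$$

For $n\in E_k$ and $m>k$ we have $|n|\le t_m$. Thus (9) and (10) give
$$-|\tau|\,b(n)=a_k(n)-a^e_k(n)+\sum_{m\ge k}\tilde e_m(n)e^{n(x_k-x_m)}.$$
The exponentials are at most $e^{4R}$. By (9) and (11),
$$\sum_{E_k}|b|\le\big(Ce^{-R/2}+o(1)\big)\varepsilon.$$
Lemma 7 and (9) give $\sum_{J_k}|b|=o(q)$. Since $-N_k/4\in-J_k$, (19) now yields
$$\sum_{n\in\pm J_k}v^*\le(C+o(1))\,q,\qquad\sum_{n\notin\pm J_k}v^*\le\big(Ce^{-R/2}+o(1)\big)\varepsilon.$$
Here $C$ is absolute. Choose $R$ with $2C\le R$ and $Ce^{-R/2}\le\frac12$, and then take $L$ large. This gives the first two bounds in (7).

By Lemma 4(a), the right side of (P) is a fixed real-analytic $\mathcal G$-valued function of
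$$(\delta,\mu_j,\zeta_j,\delta h_j)\in\mathbb R\times\mathbb R\times\mathbb C\times\mathcal A_3$$
near the origin. It vanishes when its first argument is zero. All four arguments have Wiener norm $o(1)$. Its power series therefore gives $\|\varphi^*\|\le C\delta\le q^2$.

**Compactness and continuity.** Give $\mathcal K$ the product topology, with locally uniform convergence for each $\varphi_j$. It is nonempty and convex, and it is compact by the theorems of Montel and Tychonoff.

Our map uses $\varphi_j$ only on $\{|\xi|\ge2\}$, where this convergence implies uniform convergence of $\xi^2\varphi_j$. For each fixed $k$, the defining series converge uniformly on $\mathcal K$. This follows from the bounds
$$|e_m(n)|\le C\frac{|n|}{N_m}e^{2|n|/N_m},\qquad |V_m(n)|\le C\frac{|n|}{N_m}\quad(|n|\le t_m)$$
and the exponential factors used in Lemma 5. So the map is continuous, and the Schauder–Tychonoff theorem gives a fixed point. ∎

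## 6. Proofs of the theorems

Fix the configuration of Proposition 8. Constants may now depend on all the parameters, but not on the site.

### Proof of Theorem 2

**Step 1: the field.** By (9), the series $W=W_e+\sum W_k$ converges locally uniformly in $\{|x|<L\}$ outside the discs $\{|\xi|\le1\}$.

The bands $E_k$, $k\geq1$, partition the negative integers. So (E) and its reflection give
$$\sum_me_m(n)e^{-nx_m}=0\qquad\text{for every }n\neq0.$$
The two formulas in (10) therefore agree, and $a_k(n)$ is the true coefficient of $W-W_k$ near row $k$. Consequently $W=g_j+h_j$ for $1<|\xi|<3$, and $S_k(n)$ is the coefficient of $e^{n(z-x_k)}$ in $W^2$ on $\Gamma_k$.

**Step 2: all forces vanish.** Let $k\ge1$ and $|n|\le t_k$. Apply Cauchy's theorem to $W^2e^{-n(z-x_k)}$ between $\Gamma_k$ and $\Gamma_{k+1}$:
$$S_{k+1}(n)e^{n(x_k-x_{k+1})}-S_k(n)=\hat F(n)+V_k(n).$$
By (S) for $k$ and $k+1$, the left side equals $V_k(n)$. Hence $\hat F(n)=0$. Together with (F), this gives $F_j=0$ on row $k$. Negative rows follow by reflection.

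Row $0$ has one site. Its force is the difference between the means of $W^2$ on $\Gamma_1$ and on $-\Gamma_1$. By (S), this difference is $\hat\sigma_+(0)-\hat\sigma_-(0)=0$.

**Step 3: a smooth solution in the slab.** Define $w=1-\kappa W$ outside the discs $\{|\xi|\le1\}$. In the pairwise disjoint discs $\{|\xi|<3\}$ define
$$w=1-\kappa h_j(\xi)+w_{H_j}\big((\xi-\zeta_j)/s_j\big).$$
The two definitions agree on the overlap by (P). At every site,
$$\operatorname{Res}w^2=\kappa^2F_j-2\kappa\operatorname{Res}(g_j+h_j)=0.$$
In the variable $\eta=(\xi-\zeta_j)/s_j$ we have $w=1+H_j+w_{H_j}$. After deforming the contour, Lemma 4(c) applies. Thus $w$ is a smooth steady solution $(U,P)$ in $\{|x|<L\}$, with $P=-|w|^2/2$ outside the discs $\{|\xi|\le1\}$.

By (8) and (16), $W$ is uniformly bounded in the strips $\{|x-x_k|\le3/N_k\}$ outside those discs. The maximum principle bounds it between the strips. Cauchy estimates and Lemma 4(b) give $|\nabla^mU|\le C_mN_k^m$, where $k$ is the nearest row. Hence
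$$|\nabla^mU|\le C_m(L-|x|)^{-m}.$$
The pressure is bounded outside the discs, and inside them by $\nabla P=-U\cdot\nabla U$.

**Step 4: matching at $x=\pm L$.** Fix $n$ and let $k\to\infty$. By (9) and (10), the $n$-th Fourier coefficient of $W-W_e$ on $\Gamma_k$ is $O(|n|/N_k)$. By (S) and (17), the $n$-th Fourier coefficient of $W^2$ on $\Gamma_k$ is
$$S_k(n)e^{-3n/N_k}\longrightarrow\hat\sigma_+(n).$$
Since $W$ is bounded, we obtain, weakly-$*$ in $L^\infty(dy)$,
$$W|_{\pm\Gamma_k}\rightharpoonup W_e(\pm L+iy),\qquad W^2|_{\pm\Gamma_k}\rightharpoonup\sigma_\pm.$$
By (1), (4) and (5), the fluxes through $\pm\Gamma_k$ satisfy
$$U_1\rightharpoonup U_\pm,\qquad U_1^2+P\rightharpoonup U_\pm^2+p_\pm,\qquad U_1U_2\rightharpoonup0.$$
These limits are the fluxes of the two exterior states in Theorem 2. Extend $(U,P)$ by those states. Integrate by parts against a test function between $-\Gamma_k$ and $\Gamma_k$, and on $\{|x|>L\}$. As $k\to\infty$, the boundary terms cancel and the omitted strips contribute nothing, by boundedness. So $(U,P)$ is a weak solution on the cylinder.

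**Step 5: dissipation.** The energy flux $(P+|U|^2/2)U$ is divergence free wherever the solution is smooth. It vanishes on every line $\pm\Gamma_k$ and in $\{x>L\}$. In $\{x<-L\}$ it equals $(D_0(y),0)$, because
$$(p_-+\tfrac12U_-^2)\,U_-=D_0.$$
The same integration by parts gives $D=D_0\,\mathcal H^1|_{\{x=-L\}}$. ∎

### Proof of Theorem 1

For $0\le t\le1$ and $x\ge0$ put
$$u(t,x,y)=U(x-L-2+t,\,y)-(1,0),\qquad p(t,x,y)=P(x-L-2+t,\,y).$$
For $x<0$ put
$$u(t,x,y)=-u(t,-x,\pi-y),\qquad p(t,x,y)=p(t,-x,\pi-y).$$
Both formulas give weak solutions, by Galilean and rotational invariance. Both equal $u=(\alpha\cos y,0)$, $p=p_-$ for $|x|<2-t$, so they fit together. For $|x|>2L+2$ we have $u=0$ and $p=p_+$. We may therefore regard $(u,p)$ as a solution on $(\mathbb R/2\pi K\mathbb Z)^2$, for a large integer $K$.

The two slabs translate rigidly, so $u\in C_tL^2$ and their energy is constant. The shear region between them has width $2(2-t)$. Hence
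$$\|u(t)\|_{L^2}^2=\|u(0)\|_{L^2}^2-2\pi K\alpha^2\,t.$$

Property 3 follows from Theorem 2. Together with boundedness, it gives
$$|u(t,X+h)-2u(t,X)+u(t,X-h)|\le C\min\Big(1,\frac{|h|^2}{\operatorname{dist}(X,\Sigma_t)^2}\Big).$$
For $r\ge1$, the $r$-th power of the right side has integral at most $C_r|h|$. By the characterization of Besov spaces through second differences, this is property 2.

Rescaling space and time gives the standard torus and any $T>0$. For $d>2$, extend the solution independently of the other variables, with the other velocity components zero. ∎

### Proof of Corollary 3

Consider $(U,P)(-L+\lambda x,\lambda y)$ as $\lambda\downarrow0$. These steady solutions are uniformly bounded. The derivative bounds are invariant under this scaling, so a subsequence converges smoothly on compact subsets of $\{x\ne0\}$. By boundedness, it also converges in $L^r_{\rm loc}(\mathbb R^2)$ for every finite $r$.

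The equations and the energy balance pass to the limit. The limit satisfies $|\nabla^mu|\le C_m|x|^{-m}$, which gives the Besov regularity as above. Its dissipation is $D_0(0)\,\mathcal H^1|_{\{x=0\}}$, and $D_0(0)=\alpha(1+\alpha)>0$. ∎
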